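\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Qb{\overline{\mathbb{Q}}}
\def\cO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cY{\mathcal{Y}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}
\def\fH{\mathfrak{H}}
\def\fp{\mathfrak{p}}
\def\fP{\mathfrak{P}}
\def\bu{\mathbf{u}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\Spin{\operatorname{Spin}}
\def\Cl{\operatorname{Cl}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Lie{\operatorname{Lie}}
\def\Tr{\operatorname{Tr}}
\def\disc{\operatorname{disc}}
\def\Gal{\operatorname{Gal}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
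\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Ordinary reduction above almost every rational prime]{Ordinary reduction above almost every rational prime\\ for $\GL_2$-type abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an absolutely simple $\GL_2$-type abelian variety of dimension $g$ over a number field $F$, not of type IV. We show that for all but $O(x^{1-1/(60g^2)})$ rational primes $p\le x$, the variety $A$ is ordinary at \emph{every} prime of $F$ above $p$, whatever its residue degree. The statement fails for every such variety of type IV. For real multiplication by a fixed ring of integers, the implied constant is polynomial in $[F:\Q]$ and the Faltings height, and so is the least prime above which all reductions are ordinary. The proof constructs many abelian varieties isogenous to a fixed one, shows that their moduli points collide modulo each exceptional prime, and estimates an interpolation determinant.
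\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $F\subset\Qb$ and a $g$-dimensional abelian variety $A/F$. A prime of good reduction is \emph{ordinary} if the Verschiebung of the reduction is \'etale. We call a rational prime $p$ \emph{totally ordinary} for $A$ if $A_{\Qb}$ has good ordinary reduction at every prime of $\Qb$ above $p$, and we put
\[
\cE_A(x):=\#\{p\le x: p\text{ is not totally ordinary for }A\}.
\]

A conjecture attributed to Serre says that the ordinary primes have density $1$ over some finite extension of $F$. It holds for $g\le2$ \cite{Og,Sa}, and under various conditions on the monodromy group or the endomorphisms \cite{Pi,Su,Fi}. Wang and Zhang \cite[Theorem~1.3]{WZ} consider absolutely simple $A$, not of type IV, such that $\End_F(A)\otimes\Q$ contains a field of degree $g$. They obtain a positive density of ordinary primes if some rational prime below a degree $1$ prime of $F$ is inert in that field, or splits there into two primes of equal degree.

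A density in $F$ only sees primes of residue degree $1$. Even density $1$ says nothing about the other primes above $p$, although these decide whether the Weil restriction of $A$ is ordinary at $p$, or whether a Hilbert modular form is $p$-ordinary. The aim of this paper is to treat all residue degrees at once, and to do so uniformly in $A$. The first theorem determines exactly which simple $\GL_2$-type varieties are totally ordinary at almost all $p$. Throughout,
\[
\delta(g):=\frac1{60g^2}.
\]

\begin{theorem}\label{main}
Let $A/F$ be absolutely simple of dimension $g$, and suppose that $\End_{\Qb}(A)\otimes\Q$ contains a number field of degree $g$.
\begin{enumerate}[label=\rm(\arabic*)]
\item If $A_{\Qb}$ is not of type IV, then $\cE_A(x)\ll_A x^{1-\delta(g)}$.
\item If $A_{\Qb}$ is of type IV, then for a positive density of rational primes $p$, no prime above $p$ is ordinary.
\end{enumerate}
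\end{theorem}

\begin{theorem}\label{uniform}
For every totally real field $K$ of degree $g$ there is a constant $C$ with the following property. Let $A/F$ be a $g$-dimensional abelian variety, not of CM type over $\Qb$, with an embedding $\cO_K\hookrightarrow\End_{\Qb}(A)$. Let $d=[F:\Q]$, and let $h\geq1$ be an upper bound for the stable Faltings height of $A$. Then
\[
\cE_A(x)\le(2dh)^C\,x^{1-\delta(g)}\qquad(x\ge2),
\]
and $A$ has a totally ordinary prime $p\le(2dh)^C$.
\end{theorem}

Since $\cE_A$ only depends on $A_{\Qb}$ up to isogeny, and $\cE_{A\times A'}\le\cE_A+\cE_{A'}$, Theorem~\ref{main} gives Serre's conjecture with no extension of the base field.

\begin{corollary}\label{noextension}
Suppose that every simple factor of $A_{\Qb}$ is as in Theorem~\ref{main}\,(1). Then the ordinary primes of $A$ have density $1$ over $F$ itself, whether or not the factors and their endomorphisms are defined over $F$. The same holds for $\operatorname{Res}_{F/\Q}A$ over $\Q$.
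\end{corollary}

\begin{remark}
We compare these statements with earlier work, and record their limits.
\begin{enumerate}[label=(\arabic*)]
\item Theorem~\ref{main}\,(1) covers all the varieties of \cite[Theorem~1.3]{WZ} and needs no splitting condition. The condition imposed there never holds if, for example, the field is Galois with group $(\Z/3)^2$.
\item The arguments of \cite{Og,Sa,Su,Fi,WZ} combine bounds on Frobenius traces with the Chebotarev density theorem. The proof of Theorem~\ref{uniform} uses neither. Results over the base field itself, in the spirit of Corollary~\ref{noextension}, are due to Sawin \cite{Sa} for abelian surfaces and to Can and Lin \cite{CL} for K3 surfaces.
\item The exponent is far from the expected truth. For a non-CM elliptic curve over $\Q$, the bound $O(x^{3/4})$ in \cite{El}, which rests on \cite{Ka}, is better than ours.
\item We do not prove Serre's conjecture for general abelian varieties. Our construction uses that a $2\times2$ matrix times its symplectic adjoint is a scalar, which fails in higher rank.
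\end{enumerate}
\end{remark}

For modular forms, the result reads as follows.

\begin{theorem}\label{forms}
Let $f$ be a non-CM newform whose coefficient field $K_f$ has degree $g$. Assume either that $F=\Q$ and $f$ has weight $2$, or that $f$ is a Hilbert newform of parallel weight $2$ and trivial character over a totally real field $F$, with an associated abelian variety $A_f/F$. Then for all but $O(x^{1-\delta(g)})$ primes $p\le x$,
\[
\lambda\nmid a_\fp(f)\quad\text{for all primes $\fp\mid p$ of $F$ and all primes $\lambda\mid p$ of $K_f$.}
\]
\end{theorem}

The variety $A_f$ exists, for instance, when $[F:\Q]$ is odd \cite[Theorem~B]{Zh}.

The upper bounds all come from a statement about pairs of abelian varieties. An \emph{RM variety} will mean an abelian variety of dimension $g=[K:\Q]$ with an action of $\cO_K$ and an $\cO_K$-linear principal polarization. We write $\dagger$ for adjoints.

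\begin{theorem}\label{pairs}
There is a constant $C=C(K)$ with the following property. Let $A,A'$ be RM varieties over a number field of degree $d$, of Faltings height at most $h$, where $h\ge1$. Assume that $A'$ is not of CM type. Let $\mathcal P$ be the set of primes $p$ lying below a prime of $\Qb$ at which both have good reduction and there is an $\cO_K$-linear isogeny $\pi:\bar A\to\bar A'$ such that
\begin{enumerate}[label=\rm(\arabic*)]
\item $\pi^\dagger\pi=p$ and $\Lie(\pi)=0$;
\item $\Lie(\pi^\dagger)$ is not invertible.
\end{enumerate}
Then $\#\{p\in\mathcal P:p\le x\}\le(2dh)^Cx^{1-\delta(g)}$ for all $x\ge2$.
\end{theorem}

In the application, $A'$ is a Galois conjugate of $A$ and $\pi$ is the relative Frobenius. Unlike the Frobenius endomorphism, this isogeny has a degree that does not grow with the residue degree. The proof of Theorem~\ref{pairs} has four steps. Here $Q$ is slightly larger than $x^{1/2}$ and $n$ is a large constant.
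\begin{enumerate}[leftmargin=1.6cm,label=Step \arabic*.]
\item Construct about $Q^{4gn}$ points on a fixed vector bundle over a Siegel modular variety. Each lies over a variety isogenous to a power of $A\times A'$.
\item Show that these points impose independent conditions on polynomials of degree about $D=Q^{2-1/(25g^2)}$. This uses that $A'$ is not of CM type.
\item Show, by counting definite lattices, that the points have only about $(Q^3x^{1/2})^{gn}$ distinct reductions at a prime above $p\in\mathcal P$, $p\le x$.
\item Conclude that a nonzero determinant of small height is divisible by a high power of each such prime.
\end{enumerate}

Step 1 is a form of the Kuga--Satake construction \cite{KS}, and Step 3 uses special endomorphisms in the sense of Kudla and Rapoport \cite{KR}. The device of placing lattices of growing discriminant in one larger lattice is familiar from Zarhin's trick for K3 surfaces \cite{Ch}. Step 4 follows the principle of the larger sieve \cite{Ga} and of the determinant method \cite{BP,HB}. A determinant of a different kind was recently used to find a positive proportion of ordinary primes for Ramanujan's $\Delta$ \cite{WYZ}.

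\subsection*{Overview}
Section~\ref{sec:lattices} contains three lemmas on quadratic lattices, and Section~\ref{sec:heights} the facts we need on heights and periods. Section~\ref{sec:poly} constructs the polynomial behind Step 2. Theorem~\ref{pairs} is proved in Section~\ref{sec:proof}, and the other theorems are deduced in Section~\ref{sec:app}.

\subsection*{Notation}
We view $\Qb$ inside $\C$. The field $K$ is totally real of degree $g$, with ring of integers $\cO$ and different $\mathfrak d$. The letters $\tau,\sigma$ denote its real embeddings, and $U\otimes_\Q\R=U_\R=\bigoplus_\tau U_\tau$ for a $K$-vector space $U$. A quadratic form $q$ has bilinear form $\langle u,u'\rangle=q(u+u')-q(u)-q(u')$. A lattice is \emph{integral} if $\langle\,,\rangle$ is $\cO$-valued on it, and $\disc$ is then its index in its dual for $\Tr\langle\,,\rangle$. On a Clifford algebra, $\dagger$ is the anti-involution fixing vectors. In Sections~\ref{sec:lattices}--\ref{sec:proof}, implied constants and the constants $C$, which may change from line to line, depend only on $K$ and on data declared fixed. In the end all such data are chosen in terms of $K$.

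\section{Lemmas on quadratic lattices}\label{sec:lattices}

\begin{lemma}\label{count}
Fix $r$. The integral totally positive definite $\cO$-lattices of rank $r$ and discriminant at most $X$ fall into $O(X^{(r+2)/2})$ isometry classes.
\end{lemma}

\begin{proof}
Give such a lattice $\Lambda$ the Euclidean norm $(\Tr q)^{1/2}$. Let $b_i$ be a shortest vector outside the $K$-span of $b_1,\dots,b_{i-1}$, and let $\mu_i\gg1$ be its length. The successive minima of $\Lambda$ over $\Z$ with index in $((i-1)g,ig]$ are $\asymp\mu_i$. By Minkowski's second theorem, $\prod\mu_i^g\asymp(\disc\Lambda)^{1/2}$, and so $\bigoplus\cO b_i$ has bounded index in $\Lambda$. It therefore suffices to count Gram matrices.

All conjugates of $\langle b_i,b_j\rangle\in\cO$ are $O(\mu_i\mu_j)$. If each $\mu_i$ is confined to a dyadic interval, the number of matrices is
\[
\ll\prod_{i\le j}(\mu_i\mu_j)^g=\prod_i\mu_i^{g(r+1)}\ll X^{(r+1)/2}.
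\]
There are $O((\log 2X)^r)$ choices of intervals.
\end{proof}

\begin{lemma}\label{lift}
Fix a finite set $\Sigma$ of primes containing $2$ and the primes ramified in $K$. Let $p\notin\Sigma$, and let $\Lambda^0$ be the $\cO[1/\Sigma]$-lattice with orthogonal basis $w_1,\dots,w_m,v$, where $q(w_i)=1$ and $q(v)=4^kp$. Then $\mathrm O(\Lambda^0)$ has a subgroup of index $O(1)$ each of whose elements is conjugation by some $z\in\Spin(\Lambda^0\otimes\Q)\cap\Cl^+(\Lambda^0)$.
\end{lemma}

\begin{proof}
We may take $k=0$. Complete at a prime $\mathfrak l$ of $\cO[1/\Sigma]$. The orthogonal group of a lattice over a non-dyadic local field is generated by the reflections it contains \cite[92:4]{OM}. Let $u$ be a primitive vector defining such a reflection, so that $q(u)$ divides $\langle u,\Lambda^0\rangle$. Then either $q(u)$ is a unit, or $\mathfrak l\mid p$ and $u=pw+av$ with $a$ a unit and $w$ an integral combination of the $w_i$. In the second case $q(u)/p$ is a unit.

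Thus spinor norms of elements of $\mathrm O(\Lambda^0)$ have even valuation away from $\Sigma$ and $p$. They lie in a subgroup of $K^\times/K^{\times2}$ whose order is bounded independently of $p$. We take the subgroup of $\mathrm O(\Lambda^0)$ on which the determinant and the spinor norm are trivial. Each of its elements $s$ is induced by some $z\in\Spin(\Lambda^0\otimes\Q)$.

To see that $z$ is integral at $\mathfrak l$, write $s$ as a product of reflections. Since conjugation preserves the two kinds, we may put those of the second kind last. Their number is even because the spinor norm is trivial. For two vectors $u,u'$ of the second kind, $uu'/p$ is integral and has unit spinor norm. Hence $z$ is a scalar times an integral element of unit spinor norm. As $z^\dagger z=1$, the scalar is a unit.
\end{proof}

\begin{lemma}\label{squares}
Fix a nondegenerate quadratic space $T$ of dimension $4$ over $K$, a lattice $\Gamma\subset T$, a norm on $T_\R$, a totally positive definite form $G$ on $T$, and $n\ge1$. There is an integer $M\ge1$ with the following property. For every integer $Q\ge1$ and all $u_1,\dots,u_n\in\Gamma$ of norm at most $Q$, there are $u_{n+1},\dots,u_{n+40g}\in M^{-1}\Gamma$ with
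\[
\sum_{i=1}^{n+40g}\langle t,u_i\rangle^2=M^2Q^2G(t)\qquad(t\in T).
\]
\end{lemma}

\begin{proof}
The quadratic forms on $T$ make up a $\Q$-vector space of dimension $10g$. The closed convex cone generated by the squares $\langle\cdot,u\rangle^2$, $u\in\Gamma$, consists of the forms that are positive semidefinite at every $\tau$. So $G$ is interior to the cone generated by finitely many squares.

If $M$ is large, $M^2Q^2G-\sum_{i\le n}\langle\cdot,u_i\rangle^2$ lies in this smaller cone. It also lies in a lattice independent of $M$ and $Q$. By Carath\'eodory's theorem it is a nonnegative combination of at most $10g$ linearly independent generators. The coefficients are rational, with denominators dividing a fixed integer $M_0$. By Lagrange's theorem each is a sum of four squares of elements of $M_0^{-1}\Z$. Take $M$ divisible by $M_0$.
\end{proof}

\section{Results on heights and periods}\label{sec:heights}

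\subsection{Bounded sections}
Let $\cM_r/\Z[1/3]$ be the fine moduli scheme of principally polarized abelian varieties of dimension $r$ with full level $3$ structure. It carries the bundles $\Lie$ and $\omega=\det\Lie^\vee$. For $P\in\cM_r(\Qb)$ and a place $w$ of $\Qb$, the fibre $\Lie_P$ has a norm. It comes from the semi-abelian model if $w$ is finite, and from the Riemann form otherwise. The normalized Arakelov degree of $\omega_P$ is the Faltings height up to an additive constant, and it is bounded below.

Let $\mathcal V$ be a tensor product of copies of $\Lie$, $\Lie^\vee$ and $\omega$. Call a section $s$ of $\mathcal V$ over $\cM_r$ \emph{bounded} if, for all $P$, we have $\|s(P)\|_w\le1$ at finite places and $\|s(P)\|_w\ll_s1$ at infinite places.

\begin{lemma}\label{bounded}
Every point of $\cM_{r,\Q}$ has a basis of Zariski neighbourhoods $\{f\ne0\}$, where $f$ is a bounded section of a positive power of $\omega$ such that
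\begin{enumerate}[label=\rm(\arabic*)]
\item $\|f(P)\|_w<1$ whenever $P$ has bad reduction at $w$;
\item for every section $s$ of $\mathcal V$ on $\{f\neq0\}$ and every large $a$, a positive integer multiple of $f^as$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following facts from \cite[Chapters~IV, V]{FC}. The moduli stack of principally polarized abelian varieties has a toroidal compactification, proper over $\Z$, to which the universal family extends as a semi-abelian scheme. Let $\overline\cM$ be its normalization in $\cM_r$. Over $\Q$, a power of $\omega$ descends to an ample bundle on the minimal compactification, in which $\cM_{r,\Q}$ is open.

By ampleness we can choose $f$ nonzero at the given point, and vanishing both on the boundary and outside a given neighbourhood. For large $a$, the section $f^as$ extends to $\overline\cM_\Q$ and vanishes on the boundary. The metric of $\mathcal V$ grows at most like a power of a logarithm near the boundary \cite[Theorem~3.1]{Mu}, so the archimedean norms of $f$ and $f^as$ are bounded. After multiplication by positive integers, both extend to $\overline\cM$ and vanish on its boundary. The assertions at finite places now follow from properness and the uniqueness of semi-abelian models.
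\end{proof}

From now on, a \emph{field of definition} of an RM variety is required to contain the Galois closure of $K$ and to make the $12$-torsion rational. This costs an extension of bounded degree. Over such a field the variety is semistable, all its endomorphisms and polarizations are defined \cite{Si}, and $\Lie A$ is the sum of $g$ lines $\Lie_\tau A$ on which $K$ acts through $\tau$.

\begin{corollary}\label{heights}
Let $A$ be an RM variety with a field of definition $F$ of degree $d$, and of Faltings height at most $h$, where $h\ge1$.
\begin{enumerate}[label=\rm(\arabic*)]
\item $A$ has $O(dh)$ primes of bad reduction.
\item Its moduli point has Weil height $O(h)$ in a suitable fixed projective embedding of $\cM_{g,\Q}$.
\item The normalized Arakelov degree of each $\Lie_\tau A$ is $O(h)$ in absolute value.
\end{enumerate}
\end{corollary}

\begin{proof}
Cover $\cM_{g,\Q}$ by finitely many affine sets as in Lemma~\ref{bounded}. The product formula, applied to an $f$ with $f(A)\ne0$, gives (1). Finitely many bounded sections of one power of $\omega$ define an embedding, which gives (2).

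Finitely many bounded sections generate $\Lie^\vee\otimes\omega^k$ for some $k$. One of them is nonzero on $\Lie_\tau A$, so the degree of this line is at most $Ch$. The lines are orthogonal at infinite places, and the idempotents of $K\otimes F$ have bounded denominators. Hence the $g$ degrees add up to minus the Faltings height, up to $O(1)$. This proves (3).
\end{proof}

\subsection{Period points}
Let $H=K^2$ with its determinant form $\psi$, and let $H_\Z=\cO\oplus\mathfrak d^{-1}$, which is self-dual for $\Tr\psi$. Let $\fH$ be the set of $K$-linear complex structures $J$ on $H_\R$ polarized by $\Tr\psi$. It is a product of $g$ upper half-planes. The complex RM varieties are the $A_J=(H_\R,J)/H_\Z$. We put
\[
T=\End_K(H),\qquad\Gamma=\End_\cO(H_\Z),\qquad q(t)=\det t=t^\dagger t .
\]

\begin{lemma}\label{move}
Fix a nonempty open set $\Omega\subset\fH$. Let $A_J$, $d$, $h$ be as in Corollary~\ref{heights}. There is $\mu\in\SL_{\cO[1/2]}(H_\Z[1/2])$ with $\mu J\mu^{-1}\in\Omega$, whose denominator is $O(dh)$.
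\end{lemma}

\begin{proof}
By reduction theory we may assume that $J=\nu(z)$, where $\nu$ lies in a fixed finite subset of $\SL_2(K)$, and $z=(z_\tau)$ satisfies $|\operatorname{Re}z_\tau|\ll1$ and $\operatorname{Im}z_\tau\asymp Y\gg1$. Then $A_J$ has a nonzero period of squared length $O(1/Y)$. Masser's matrix lemma (see \cite{Au}) says that the inverse squared length of the shortest period, averaged over the complex embeddings of $F$, is $O(h)$. Hence $Y\ll dh$.

If $k$ is divisible by a suitable fixed integer, $\nu\operatorname{diag}(2^{-k},2^k)\nu^{-1}$ preserves $H_\Z[1/2]$. For $4^k\asymp Y$, it moves $J$ into a fixed compact set. By strong approximation, $\SL_{\cO[1/2]}(H_\Z[1/2])$ is dense in $\SL_2(\R)^g$, so finitely many of its translates of $\Omega$ cover that compact set.
\end{proof}

\begin{lemma}\label{liouville}
Let $J'$ lie in a fixed compact subset of $\fH$. Suppose that $A_{J'}$ is not of CM type, and let $d,h$ be as in Corollary~\ref{heights}. If $\beta\in\Gamma\setminus K$ has norm at most $X$, where $X\ge2$, then
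\[
\|\beta J'-J'\beta\|\ge\exp\bigl(-Cdh\,X^{2g+1/20}\bigr).
\]
\end{lemma}

\begin{proof}
If $\beta$ commuted with $J'$, then $K[\beta]$ would be a reduced commutative subalgebra of $\End(A_{J'})\otimes\Q$ of degree $2g$. So it does not.

Choose an integer $a\asymp X$ such that $\beta/a$ is small, and put $\mu=a+\beta$ and $J^*=\mu J'\mu^{-1}\in\fH$. Then $J^*-J'=(\beta J'-J'\beta)\mu^{-1}$ is small and nonzero. The map $\fH\to\cM_g(\C)$ is locally injective. So $J'$ and $J^*$ give distinct moduli points, at distance $O(\|\beta J'-J'\beta\|)$.

The isogeny $\mu:A_{J'}\to A_{J^*}$ has degree $O(X^{2g})$. Hence $A_{J^*}$ has Faltings height at most $h+O(\log X)$, and both points have Weil height $O(h+\log X)$. Each conjugate of $A_{J^*}$ over $F$ is the quotient of $A_{J'}$ by an $\cO$-stable subgroup of order $\deg\mu$, with the polarization determined by $\det\mu$. The number of such subgroups is
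\[
\sum_{\mathrm N\mathfrak m=\deg\mu}\ \sum_{\mathfrak n\mid\mathfrak m}\mathrm N\mathfrak n\ll X^{2g+1/40}.
\]
So the two points are defined over a field of degree $O(dX^{2g+1/40})$. Liouville's inequality gives the result.
\end{proof}

\section{An interpolation polynomial}\label{sec:poly}

Let $J,J'$ lie in a fixed compact subset of $\fH$, with $A_{J'}$, $d$, $h$ as in Lemma~\ref{liouville}, and fix an embedding $\sigma$. We regard elements of $T_\R$ as maps $(H_\R,J)\to(H_\R,J')$. Give $T_\R$ the complex structure $u\mapsto J'u$ and the Hilbert--Schmidt norm $|\cdot|$ for the two Riemann forms. Write $(\cdot\mid\cdot)$ for the Hermitian product, linear in the first variable.

The antilinear maps in $T_\sigma$ form a complex line $T^-$, on which $q$ is negative definite. Let $\alpha:T_\R\to\C$ be a complex linear form of norm $1$ that vanishes on $T^-$ and on $T_\tau$ for $\tau\ne\sigma$. Put
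\[
Z=T_\R\oplus\C,\qquad j(u)=\bigl(u,\overline{\alpha(u)}\bigr)\in Z.
\]
Thus $j(\Gamma)$ has rank $4g$ in a complex space of dimension $2g+1$. The last coordinate will be supplied by condition (2) of Theorem~\ref{pairs}, and it is the source of the power saving.

\begin{proposition}\label{peak}
Let $Q$ be large, put $R=\lfloor Q^{1/(25g^2)}\rfloor$ and $D=Q^2/R$, and assume $dh\le R^{1/2}$. There is a polynomial $\Phi$ on $Z$ with $\Phi(0)=1$ such that
\begin{enumerate}[label=\rm(\arabic*)]
\item $|\Phi(j(u))|\le\exp(|u|^2/R-R/2)$ for all $u\in\Gamma$ with $0<|u|\le Q$;
\item $|\Phi(z)|\le e^{O(D)}$ for $|z|\ll Q$.
\end{enumerate}
\end{proposition}

Put $\rho=R^2\log Q$ and $\eta=R^{-5g^2-7g}$. Let $U\subset T$ be the $K$-span of the $u\in\Gamma$ with $|u|\le\rho$ and $|\alpha(u)|\le\eta$.

\begin{lemma}\label{forms-lemma}
There are at most $2g$ complex linear forms $\ell_i$ on $T_\R$, real numbers $b\ge1$ and $E\ge0$, and an integer $L$ with $R\le L\le R^{10g+2}$, such that:
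\begin{enumerate}[label=\rm(\alph*)]
\item for $u\in U$, each $\ell_i(u)$ is real and $|\ell_i(u)|\le|u|$;
\item if $u\in U\cap\Gamma$ and $0<|u|\le R$, then $\max_i|\ell_i(u)|\ge1/b$;
\item $\|\ell_i\|\le e^E$, and $b^2R^3(E+\log Q)=o(L)$ as $Q\to\infty$;
\item every $u\in\Gamma\setminus U$ satisfies $|u|^2>2RL$ or $|\alpha(u)|>\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $K$-independent $u_1,\dots,u_k\in\Gamma$, taking the norm of a nonzero minor gives
\begin{equation}\label{wedge}
\prod_\tau|u_1\wedge\dots\wedge u_k|_\tau\gg1,
\end{equation}
where the exterior products are taken over $\R$ in $T_\tau$. Suppose that $|u_1|,|u_2|\le\rho$, that $|u_3|\le R^{5g+2}$, and that all $|\alpha(u_i)|\le\eta$. The three $\sigma$-components are within $\eta$ of the real plane $T^-$. So the product in \eqref{wedge} is $O(\eta(\rho^2R^{5g+2})^g)=o(1)$, and the three vectors are $K$-dependent. In particular $\dim_KU\le2$.

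\textbf{Case 1:} $\dim_KU\le1$. If $U\neq0$, take the forms $(\cdot\mid b_\tau)$, where $b_\tau$ is a unit vector of $U_\tau$. If $U=0$, take no forms. The conditions hold with $b=O(1)$, $E=0$ and $L=\lfloor\rho^2/2R\rfloor$.

\textbf{Case 2:} $\dim_KU=2$. Take $L=R^{10g+2}$. Then (d) follows from the first paragraph. Let $u_1,u_2$ be independent vectors among those defining $U$, and put $\beta=u_1u_2^\dagger-u_2u_1^\dagger\in\Gamma$. Then
\[
\beta^\dagger=-\beta,\qquad\beta^2=\langle u_1,u_2\rangle^2-4q(u_1)q(u_2).
\]
Since $q$ is definite on $T^-$, there is a constant $c>0$ with
\[
-\sigma(\beta^2)\ge c\,|u_1\wedge u_2|_\sigma^2-O(\eta\rho^3).
\]
This is positive, because $|u_1\wedge u_2|_\sigma\gg\rho^{-2(g-1)}$ by \eqref{wedge} and $\eta\rho^{4g}=o(1)$. So $\beta\notin K$.

In $T_\tau$, write $u_2=(a+a'J')u_1+u'$ with $a,a'\in\R$ and $(u'\mid u_1)=0$. Put $\kappa_\tau=|u_1|_\tau|u'|$, the absolute value of the complex determinant of $u_1,u_2$. The $\tau$-component of $\beta$ is $-2a'\tau(q(u_1))J'+O(\kappa_\tau)$. Hence $\|\beta J'-J'\beta\|\ll\max_\tau\kappa_\tau$. By Lemma~\ref{liouville} with $X\asymp\rho^2$, some $\tau$ satisfies
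\[
\rho^2/\kappa_\tau\le e^E,\qquad E=R^{8g+3/4}.
\]
For this $\tau$, a real orthonormal basis of $U_\tau$ is a complex basis of $T_\tau$, with determinant at least $\kappa_\tau/\rho^2$ in absolute value. Let $\ell_1,\ell_2$ be the dual basis, extended by zero on the other components. Then (a) holds and $\|\ell_i\|\le e^E$. By \eqref{wedge} with $k=1$, (b) holds with $b\ll R^{g-1}$. Finally $b^2R^3(E+\log Q)\ll R^{10g+7/4}$, which gives (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{peak}]
For $t\ge1$, let $k$ be the least odd integer $\ge3t$, and define the polynomial $\chi_t$ by $\chi_t(\sin\vartheta)=\sin(k\vartheta)/(k\sin\vartheta)$. Then $\chi_t(0)=1$. For real $|s|\le1$ we have $|\chi_t(s)|\le1$, and $|\chi_t(s)|\le1/3$ if moreover $|s|\ge1/t$. Since $|e^{\pm i\vartheta}|\le1+2|\sin\vartheta|$, we also have
\begin{equation}\label{cheb}
|\chi_t(s)|\le(1+2|s|)^{4t}\qquad(s\in\C).
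\end{equation}
Let $a_1,a_2$ be the complex linear forms on $Z$ whose values at $j(u)$ are $\operatorname{Re}\alpha(u)$ and $\operatorname{Im}\alpha(u)$. Put $R_1=32gbR^2$ and
\[
\Phi_1=\prod_{i=1,2}\chi_{2Q/\eta}(a_i/Q)^{2L},\qquad
\Phi_2=\prod_i\chi_{bR_1}(\ell_i/R_1)^R,\qquad\Phi=\Phi_1\Phi_2 .
\]
Let $|z|\ll Q$. By \eqref{cheb} and (c), $|\Phi_2(z)|\le e^L$. Also $|\Phi_1(z)|\le e^{O(LQ/\eta)}$, and $LQ/\eta\le QR^{5g^2+17g+2}\le D$. This proves (2).

Now let $u\in\Gamma$ with $0<|u|\le Q$, and evaluate at $j(u)$. We have $|\Phi_1|\le1$. For (1) it suffices to show that $|\Phi|\le e^{-R}$, or that $|u|>R$ and $|\Phi_2|\le\exp(|u|^2/2R)$.

Suppose that $u\in U$. If $|u|\le R$, then $|\Phi_2|\le3^{-R}$ by (a) and (b). If $R<|u|\le R_1$, then $|\Phi_2|\le1$. If $|u|>R_1$, then \eqref{cheb} gives $\log|\Phi_2|\le16gbR|u|\le|u|^2/2R$.

Suppose that $u\notin U$, and apply (d). If $|u|^2>2RL$, then $|u|>R$ and $|\Phi_2|\le e^L\le\exp(|u|^2/2R)$. If $|\alpha(u)|>\eta$, then $|\Phi|\le3^{-2L}e^L\le e^{-R}$.
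\end{proof}

\section{Proof of Theorem~\ref{pairs}}\label{sec:proof}

\subsection{Reductions and parameters}
Fix $J_0\in\fH$. In Lemma~\ref{chart} we will choose a relatively compact neighbourhood $\Omega$ of $J_0$, depending only on $K$. Apply Lemma~\ref{move} to $A$ and $A'$. This replaces $d$ and $h$ by numbers at most $(2dh)^C$, and each $\pi$ by an isogeny with $\pi^\dagger\pi=4^kp$, where $4^k\le(2dh)^C$. For odd $p$ the conditions on Lie algebras are preserved. So we may assume that $A=A_J$ and $A'=A_{J'}$ with $J,J'\in\Omega$, and that $F$ is a common field of definition of degree $d$.

If $p$ is unramified in $K$, the Lie algebras of the reductions are again sums of lines indexed by $\tau$, and $\Lie(\pi^\dagger)$ vanishes on one of them. Fix $\sigma$. Call a prime $\fp$ of $F$ of good reduction, lying above such a $p$, \emph{exceptional} if over $\overline{\mathbb F}_p$ there is an $\cO$-linear isogeny $\pi:\bar A\to\bar A'$ with
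\begin{equation}\label{exc}
\pi^\dagger\pi=4^kp\le x\ \text{ for some }k\ge0,\qquad\Lie(\pi)=0,\qquad\Lie_\sigma(\pi^\dagger)=0 .
\end{equation}
It suffices to show that there are $O(dh\,x^{1-\delta(g)})$ exceptional primes with residue characteristic outside a fixed finite set, provided $x\ge(2dh)^C$. Indeed, we then apply this with $4^kx$ in place of $x$, and for smaller $x$ the theorem is trivial.

Put $\epsilon=1/(300g^2)$. Fix an even integer $n$ so large that $m=n+40g$ satisfies
\begin{equation}\label{nlarge}
(4-\epsilon)g(m+3)+48g^2<4gn .
\end{equation}
Let $Q$ be the least power of $2$ with $x\le Q^{2-2\epsilon}$, and let $R,D$ be as in Proposition~\ref{peak}. We may assume that $Q$ is large and that $dh\le R^{1/2}$. Since $1-\frac1{50g^2}<(1-\epsilon)(1-\delta(g))$, we have
\begin{equation}\label{Dsize}
D\log Q\ll x^{1-\delta(g)} .
\end{equation}

\subsection{The auxiliary points}
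Let $c_1,\dots,c_m$ be anticommuting symmetric integer matrices of size $2^m$ with square $1$. One can take left multiplication by the generators in the Clifford algebra of $\sum x_i^2$. Put
\[
B=(A\times A')\otimes\Z^{2^m},\qquad S_\Z=H_1(B,\Z)=(H_\Z\oplus H_\Z)\otimes\Z^{2^m},\qquad S=S_\Z\otimes\Q,
\]
with the product polarization. Let $J_B$ be the complex structure on $S_\R$.

Let $t\in T$ act on $H\oplus H$, and hence on $S$, by $(a,a')\mapsto(t^\dagger a',ta)$. Put $w_i=\operatorname{diag}(1,-1)\otimes c_i\in\End(B)$ and
\[
V=T\oplus Kw_1\oplus\dots\oplus Kw_m,\qquad q\Bigl(t+\sum x_iw_i\Bigr)=q(t)+\sum x_i^2 .
\]
Every $y\in V$ is self-adjoint on $S$ and satisfies $y^2=q(y)$. So $\Cl(V)$ acts on $S$, faithfully because $\dim V$ is even, and $\Spin(V)$ preserves the polarization form.

Choose an orthogonal basis $t_1,\dots,t_4$ of $T$ on which $q$ takes the values $1,1,-1,-1$. For a small rational $\epsilon_0>0$, fixed in Lemma~\ref{chart}, let
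\[
\theta=\operatorname{diag}(1-\epsilon_0,\,1-\epsilon_0,\,1+\epsilon_0,\,1+\epsilon_0)
\]
in this basis. Then $G=q-q\circ\theta$ is totally positive definite. Put
\[
\mathcal B=\{\bu=(u_1,\dots,u_n)\in\Gamma^n:|u_i|\le Q/2\},\qquad N=\#\mathcal B\asymp Q^{4gn}.
\]
For each $\bu\in\mathcal B$, choose $u_{n+1},\dots,u_m$ by Lemma~\ref{squares}. Then
\begin{equation}\label{iota}
\iota_\bu(t)=\theta t+\frac1{MQ}\sum_{i=1}^m\langle t,u_i\rangle w_i
\end{equation}
is an isometric embedding $T\to V$, within $O(\epsilon_0^{1/2})$ of the inclusion.

Write $t^\pm=(t\pm\iota_\bu t)/2$. As $\theta$ is diagonal, the $t_i^+$ are orthogonal to each other and to every $t^-$, and $\prod q(t_i^+)=(1-\epsilon_0^2/4)^2$. Hence
\[
\gamma_\bu=(1-\epsilon_0^2/4)^{-1}\,t_1^+t_2^+t_3^+t_4^+\,t_4t_3t_2t_1\in\Spin(V).
\]
Conjugation by a product of four orthogonal anisotropic vectors is $-1$ on their span and $+1$ on its complement. Therefore
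\[
\gamma_\bu t\gamma_\bu^{-1}=t^+-t^-=\iota_\bu(t)\qquad(t\in T).
\]
Let $\cL=\Gamma\oplus\bigoplus\cO w_i$. By the formulas above there is a fixed integer $c\geq1$, which we take divisible by $6$ and by the discriminant of $K$, such that
\begin{equation}\label{denom}
\iota_\bu(cQ\,\Gamma)\subset\cL,\qquad cQ^4\gamma_\bu^{\pm1}\in\End(S_\Z).
\end{equation}
Let $\Sigma$ be the set of primes dividing $c$.

Define $B_\bu=(S_\R,\gamma_\bu J_B\gamma_\bu^{-1})/S_\Z$. It is principally polarized, and a fixed symplectic basis of $S_\Z$ gives it a level $3$ structure. The map $\gamma_\bu:B\to B_\bu$ is a quasi-isogeny preserving polarizations. By \eqref{denom}, all these data are defined over $F'=F(B[3c^2Q^8])$. The extension $F'/F$ is unramified at the primes of good reduction outside $\Sigma$.

Choose generators $\partial_\tau$ of $\Lie_\tau A$ and $\partial'_\tau$ of $\Lie_\tau A'$. Define $g+1$ endomorphisms of $\Lie(A\times A')$, and hence of $\Lie B$, by
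\[
e_\tau:\partial'_\tau\mapsto\partial_\tau\quad(\text{all }\tau),\qquad e':\partial_\sigma\mapsto\partial'_\sigma ,
\]
each killing the other basis vectors. Let $r=\dim B$, let $\cY\to\cM_r$ be the total space of $\End(\Lie)^{\oplus(g+1)}$, and put
\[
P_\bu=\bigl(B_\bu,\ (\gamma_\bu e_\tau\gamma_\bu^{-1})_\tau,\ \gamma_\bu e'\gamma_\bu^{-1}\bigr)\in\cY .
\]

\subsection{Independence in characteristic zero}\label{sec:indep}
In this subsection we work over $\C$, and take $\partial_\tau,\partial'_\tau$ to be the images of a fixed nonzero vector of $H_\tau$. Let $P_0\in\cY(\C)$ be the point $(B,(e_\tau),e')$ obtained for $J=J'=J_0$. Choose local coordinates $y_1,\dots,y_s$ at $P_0$, defined over $\Q$. We take them to consist of \'etale coordinates on $\cM_r$ and of the matrix entries of the $g+1$ endomorphisms in a local frame of $\Lie$.

\begin{lemma}\label{chart}
There are $\Omega$, $\epsilon_0$ and a coordinate polydisc $\cU$ centred at $P_0$, depending only on $K$, with the following property. All $P_\bu$ lie in the concentric polydisc of half the radius, and there are holomorphic maps $\zeta_1,\dots,\zeta_n:\cU\to Z$, bounded by $O(1)$, with
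\[
Q\,\zeta_i(P_\bu)=j(u_i)\qquad(\bu\in\mathcal B).
\]
\end{lemma}

\begin{proof}
Let $H_\tau^\pm$ and $H_\tau'^\pm$ be the $(\pm i)$-eigenlines of $J$ and $J'$ in $H_\tau\otimes\C$. Let $\xi_\tau\in T_\tau\otimes\C$ have kernel $H^-_\tau$ and image $H'^-_\tau$, and choose it continuously in $J,J'$. Then $\xi_\tau$ is isotropic, and $\Lie B=\bigoplus_\tau S_{\tau,\C}/\xi_\tau S_{\tau,\C}$. The endomorphisms $e_\tau$ and $e'$ are induced by nonzero elements of the summands $\Hom(H_\tau^-,H_\tau'^-)$ and $\Hom(H_\sigma^+,H_\sigma'^+)$ of $T\otimes_\Q\C$. We denote these elements by the same letters. They are orthogonal to the $\xi_\tau$.

The vectors $\xi_\tau,e_\tau$ span the space of maps with image in $H'^-_\tau$. Hence $\langle\xi_\tau,u\rangle$ and $\langle e_\tau,u\rangle$ are complex linear coordinates on $T_\R$. The form $\langle e_\sigma,\cdot\rangle$ vanishes on $T^-$, so it is a multiple of $\alpha$, and $e'$ is a multiple of $\bar e_\sigma$. Thus
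\begin{equation}\label{coords}
\langle\xi_\tau,u\rangle,\quad\langle e_\tau,u\rangle,\quad\langle e',u\rangle
\end{equation}
are the values at $j(u)$ of a system of linear coordinates on $Z$.

Let $\mathcal Z$ be the complex manifold of tuples consisting of an isotropic line $l_\tau\subset V_\tau\otimes\C$ and an element of $l_\tau^\perp/l_\tau$ for each $\tau$, together with a second element of $l_\sigma^\perp/l_\sigma$. Such a tuple determines the Lagrangian $\bigoplus l_\tau S_{\tau,\C}$, and $g+1$ endomorphisms of the quotient. Since $\cM_r(\C)$ is locally isomorphic to the Lagrangian Grassmannian, this defines a holomorphic map to $\cY(\C)$ near the tuple giving $P_0$. It sends $(\C\iota_\bu\xi_\tau,\iota_\bu e_\tau,\iota_\bu e')$ to $P_\bu$.

This map is an immersion. First, $l_\tau$ is the annihilator of $l_\tau S_{\tau,\C}$ in $V_\tau\otimes\C$, so the map on lines is an injective equivariant morphism from a homogeneous variety. Second, the linear map $l_\tau^\perp/l_\tau\to\End(S_{\tau,\C}/l_\tau S_{\tau,\C})$ is injective, because anticommutators recover the nondegenerate form on $l_\tau^\perp/l_\tau$. So holomorphic functions on $\mathcal Z$ extend locally to $\cY(\C)$.

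Fix $t_\tau^*\in T_\tau\otimes\C$ not orthogonal to the value of $\xi_\tau$ at $J=J'=J_0$. On $\mathcal Z$, let $\tilde\xi_\tau$ be the generator of $l_\tau$ with $\langle\tilde\xi_\tau,t^*_\tau\rangle=1$. Let $\tilde e_\tau$ and $\tilde e'$ be the representatives of the remaining data that are orthogonal to $t_\tau^*$ and $t^*_\sigma$. Extend these vector-valued functions to bounded holomorphic functions on a polydisc $\cU$. Then choose $\Omega$ and $\epsilon_0$ so small that, for each $\sigma$, the tuples above lie where the extensions are valid and all $P_\bu$ lie in the half polydisc.

By \eqref{iota}, $\langle\iota_\bu t,t_\tau^*\rangle=\langle\theta t,t_\tau^*\rangle$ does not depend on $\bu$. Hence
\[
\iota_\bu\xi_\tau=\langle\theta\xi_\tau,t_\tau^*\rangle\,\tilde\xi_\tau(P_\bu),\qquad
\iota_\bu e_\tau=\tilde e_\tau(P_\bu)+\langle\theta e_\tau,t_\tau^*\rangle\,\tilde\xi_\tau(P_\bu),
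\]
and likewise for $e'$. The $w_i$-components of the left-hand sides are the numbers \eqref{coords} for $u=u_i$, divided by $MQ$. The right-hand sides therefore provide $\zeta_i$.
\end{proof}

\begin{proposition}\label{independent}
There is an integer $D_1\ll D$ such that the $N$ points $P_\bu$ impose independent conditions on polynomials of degree at most $D_1$ in $y_1,\dots,y_s$.
\end{proposition}

\begin{proof}
Let $\zeta_i^T$ be the $T_\R$-component of $\zeta_i$, and define on $\cU$
\[
f_\bu=\prod_{i=1}^n\Phi\bigl(Q\zeta_i-j(u_i)\bigr)\exp\Bigl(\frac2R\,(Q\zeta_i^T\mid u_i)\Bigr).
\]
With $|\bu|^2=\sum_{i\le n}|u_i|^2$, we have
\[
|f_\bu(P_{\bu'})|\,e^{-(|\bu|^2+|\bu'|^2)/R}=\prod_{i=1}^n|\Phi(j(u_i'-u_i))|\,e^{-|u_i'-u_i|^2/R}.
\]
By Proposition~\ref{peak}, this equals $1$ if $\bu=\bu'$ and is at most $e^{-R/2}$ otherwise. Moreover $|f_\bu|\le e^{O(D)}$ on $\cU$.

By Cauchy's estimates, the Taylor polynomial of $f_\bu$ of degree $D_1$ differs from $f_\bu$ by at most $2^{-D_1}e^{O(D)}$ on the half polydisc. Choose $D_1\ll D$ making this less than $e^{-D}$. Since $N(e^{-R/2}+e^{-D})=o(1)$, the matrix of values of the Taylor polynomials is strictly diagonally dominant after the above scaling of rows and columns. So it is invertible.
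\end{proof}

\subsection{Collisions modulo an exceptional prime}

\begin{proposition}\label{collide}
Let $\fp$ be exceptional, with $p\notin\Sigma$, and let $\fP\mid\fp$ be a prime of $\Qb$. Choose $\partial_\tau,\partial'_\tau$ over $F$, of norm $1$ at $\fp$. If $Q$ is larger than a constant, the points $P_\bu$ have at most $N/2$ distinct reductions modulo $\fP$.
\end{proposition}

\begin{proof}
Let $\pi$ be as in \eqref{exc}, and let $v\in\End(\bar B)$ be induced by $(a,a')\mapsto(\pi^\dagger a',\pi a)$. It is self-adjoint, it anticommutes with the $w_i$, and $v^2=4^kp$. So $w_1,\dots,w_m,v$ span a lattice $\Lambda^0$ as in Lemma~\ref{lift}, in a totally positive definite space $W$, and $\Cl(\Lambda^0)$ maps to $\End(\bar B)[1/\Sigma]$.

By \eqref{exc}, $v$ acts on $\Lie\bar B$ as a linear combination of the $e_\tau$ with $\tau\ne\sigma$. Its products with each $e_\tau$ and with $e'$ therefore vanish, in either order. The $w_i$ anticommute with these endomorphisms. Consequently
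\begin{equation}\label{commute}
\Cl^+(\Lambda^0)\text{ commutes with all $e_\tau$ and with $e'$ on }\Lie\bar B .
\end{equation}

Let a hat denote the tensor product with $\prod_{\ell\in\Sigma}\Z_\ell$. Specialization identifies the product of the Tate modules of $\bar B$ at $\Sigma$ with $\hat S_\Z$. Under this identification $v$ becomes an element of $\hat\Gamma$, and $\hat W$ a subspace of $\hat V$. Put $\Gamma'=cQ\,(v^\perp\cap\hat\Gamma)$. It spans the orthogonal complement of $\hat W$ and has rank $3g$ over each $\Z_\ell$.

We use the standard inequality $\disc(X^\perp)\le\disc(X)\disc(Y)$, for a nondegenerate sublattice $X$ of an integral lattice $Y$. It gives $\disc\Gamma'\ll(4^kQ^6)^g$. Now define
\[
\cL_\bu=\gamma_\bu^{-1}\hat\cL\gamma_\bu\subset\hat V,\qquad\Lambda_\bu=\Lambda^0\cap\cL_\bu\subset W .
\]
Then $\Lambda_\bu$ is an integral $\cO$-lattice of rank $m+1$ with $\Lambda_\bu[1/\Sigma]=\Lambda^0$. By \eqref{denom}, $\Gamma'\subset\cL_\bu$, and $\hat\Lambda_\bu$ is its orthogonal complement there. The discriminant of $\cL_\bu$ is fixed. Away from $\Sigma$, the discriminant of $\Lambda_\bu$ is $p^g$. Therefore
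\[
\disc\hat\Lambda_\bu\ll(4^kQ^6)^g,\qquad\disc\Lambda_\bu\ll(xQ^6)^g\le Q^{(8-2\epsilon)g}.
\]
We partition $\mathcal B$ in four stages.

(i) Sort the $\bu$ by the isometry class of $\Lambda_\bu$. By Lemma~\ref{count} there are $O(Q^{(4-\epsilon)g(m+3)})$ classes. In each, choose one of its lattices $\Lambda$ and isometries $s_\bu:\Lambda_\bu\to\Lambda$. They belong to $\mathrm O(\Lambda^0)$. Extend them to $\hat V$ by the identity on $\Gamma'$.

(ii) Sort by the lattice $s_\bu\cL_\bu$. It lies between $\hat\Lambda\oplus\Gamma'$ and its dual, and the quotient of these two has order $O(Q^{16g})$. Modulo $\hat\Lambda$ it is torsion-free of rank $3g$, so it is generated by $3g$ elements. There are thus $O(Q^{48g^2})$ possibilities.

(iii) Sort by the left coset of $s_\bu$ for the subgroup in Lemma~\ref{lift}. There are $O(1)$ cosets. Fix a member $\bu_0$ of each resulting class. For every $\bu$ in the class, $s_\bu^{-1}s_{\bu_0}$ is induced by some $z_\bu\in\Spin(W)\cap\Cl^+(\Lambda^0)$. Since $z_\bu$ commutes with $\Gamma'$, it conjugates $\cL_{\bu_0}$ to $\cL_\bu$. So $k_\bu=\gamma_\bu z_\bu\gamma_{\bu_0}^{-1}$ lies in the stabilizer $\mathcal K$ of $\hat\cL$ in $\Spin(\hat V)$, which is a fixed compact group.

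(iv) Let $\mathcal K_3\subset\mathcal K$ be the open subgroup that preserves $\hat S_\Z$ and acts trivially on $S_\Z/3S_\Z$. Sort by the coset $\mathcal K_3k_\bu$. There are again $O(1)$ possibilities.

Let $\bu,\bu'$ lie in the same final class, and put $z=z_{\bu'}z_\bu^{-1}$. Consider the quasi-isogeny
\[
\gamma_{\bu'}\,z\,\gamma_\bu^{-1}:\bar B_\bu\longrightarrow\bar B_{\bu'} .
\]
It and its inverse have denominators supported on $\Sigma$. On the Tate modules at $\Sigma$ it acts by $k_{\bu'}k_\bu^{-1}\in\mathcal K_3$. So it is an isomorphism respecting the level structures. It respects the polarizations because $z^\dagger z=1$, and the $g+1$ endomorphisms of the Lie algebras by \eqref{commute}. Hence $P_\bu$ and $P_{\bu'}$ have the same reduction.

By \eqref{nlarge}, the number of classes is $o(N)$, uniformly in $\fP$.
\end{proof}

\subsection{The determinant}
By Lemma~\ref{bounded} we can write $y_i=Y_i/Y_0$. Here $Y_0$ is a bounded section of some $\omega^a$ that does not vanish at $P_0$. Each $Y_i$ is either a bounded section of $\omega^a$, or a bounded section of $\End(\Lie)^\vee\otimes\omega^a$ applied to one of the $g+1$ endomorphisms. We make this choice before choosing $\cU$, so that $Y_0$ has no zero on $\cU$.

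Through $\gamma_\bu$, the vectors $\partial_\tau,\partial'_\tau$ give a basis of $\Lie B_\bu$. This trivializes $\omega$, and the $Y_i(P_\bu)$ become numbers. By Proposition~\ref{independent}, there are monomials $\mathsf m_1,\dots,\mathsf m_N$ of degree $D_1$ in $Y_0,\dots,Y_s$ with
\[
\Delta=\det\bigl(\mathsf m_i(P_\bu)\bigr)_{i,\bu}\ne0 .
\]
Rescaling the $\partial_\tau,\partial'_\tau$ multiplies each row by a nonzero constant. So $\Delta$ is homogeneous in each of these $2g$ vectors, of degree $O(ND)$, and it is nonzero for every choice of them. Choose them over $F$, so that $\Delta\in F'$.

For a place $w$ of $F'$, let $|\cdot|_w$ extend the usual absolute value of $\Q$, and put $n_w=[F'_w:\Q_w]/[F':\Q]$. Let $\|\Delta\|_w$ be the value of $|\Delta|_w$ after the $2g$ vectors are rescaled to have norm $1$ at $w$. The product formula and Corollary~\ref{heights}\,(3) give
\begin{equation}\label{lower}
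\sum_wn_w\log\|\Delta\|_w\ge-CNDh .
\end{equation}
We now bound each term from above, using the rescaled vectors.

If $w$ is infinite, the vectors are orthonormal and $\Lie(\gamma_\bu)$ is an isometry. So $|Y_i(P_\bu)|_w\ll1$, and $\log\|\Delta\|_w\le CND$.

If $w$ is finite, the vectors span a sublattice of the integral Lie algebra that contains a fixed power of $c$ times it. By \eqref{denom}, $\Lie(\gamma_\bu)^{\pm1}$ has norm at most $|cQ^4|_w^{-1}$. Hence $\log\|\Delta\|_w\le CND\log|cQ|_w^{-1}$. This bound is $0$ outside $\Sigma$.

Finally, let $w$ lie above an exceptional $\fp$ with $p\notin\Sigma$. The matrix is integral at $w$, and points with the same reduction give columns that are proportional modulo $w$. By Proposition~\ref{collide}, the matrix has rank at most $N/2$ modulo $w$. Since $F'/F$ is unramified at $\fp$, the determinant is divisible by $\fp^{\lceil N/2\rceil}$. Thus
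\[
\sum_{w\mid\fp}n_w\log\|\Delta\|_w\le-\frac N{2d}\log\mathrm N\fp .
\]

Comparing with \eqref{lower} and using \eqref{Dsize}, we obtain
\[
\sum_{\fp\text{ exceptional},\ p\notin\Sigma}\log\mathrm N\fp\ll dD\,(h+\log Q)\ll dh\,x^{1-\delta(g)} .
\]
This proves Theorem~\ref{pairs}.\qed

\section{Applications of Theorem~\ref{pairs}}\label{sec:app}

\subsection{Applications to abelian varieties}

\begin{proof}[Proof of Theorem~\ref{uniform}]
The $\cO$-module $H_1(A,\Z)$ is projective of rank $2$, and the complex structure orients it at each real place. There are finitely many such oriented modules up to isomorphism. So $A$ has an isogeny of bounded degree to an RM variety. After changing $d$ and $h$ by bounded factors, we may assume that $A$ is an RM variety and $F$ is a field of definition. By Corollary~\ref{heights}\,(1), bad reduction accounts for $O(dh)$ primes.

Let $\fP$ be a prime of $\Qb$ above $p$ at which $A$ has good, non-ordinary reduction. Choose $\phi\in\Gal(\Qb/\Q)$ that fixes $\fP$ and induces the $p$-th power map on its residue field. The conjugate $A'=A^\phi$ reduces at $\fP$ to $\bar A^{(p)}$, compatibly with the $\cO$-action and the polarization. The relative Frobenius $\pi:\bar A\to\bar A^{(p)}$ satisfies $\pi^\dagger\pi=p$ and $\Lie(\pi)=0$. Its adjoint is the Verschiebung, which is not \'etale. So $p$ belongs to the set $\mathcal P$ attached to $(A,A')$.

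The variety $A'$ only depends on $\phi|_F$, so at most $d$ pairs occur. Each pair is defined over a field of degree at most $d^2$. Also $A'$ has the same height as $A$ and is not of CM type. Theorem~\ref{pairs} now bounds $\cE_A(x)$. When $x$ is a large enough power of $2dh$, this bound is less than the number of primes up to $x$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mathcal D=\End_{\Qb}(A)\otimes\Q$. Let $E$ be its centre, $e=[E:\Q]$, and $t^2=[\mathcal D:E]$. The hypothesis gives $te\ge g$, and $t^2e$ divides $2g$. So $(t,e)$ is $(1,g)$, $(1,2g)$ or $(2,g/2)$.

We use Shimura's description of the exceptional endomorphism algebras \cite[\S4]{Sh}. It says in particular that no simple complex abelian variety has an endomorphism algebra of either of the following kinds: type III with $e=g/2$; or type IV with $(t,e)=(1,g)$ or $(2,g/2)$, where every embedding of $E$ has the same multiplicity in the Lie algebra as its complex conjugate.

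(1) If $A$ is not of type IV, it is not of CM type. The algebra $\mathcal D$ is then a totally real field of degree $g$, or a totally indefinite quaternion algebra over a totally real field of degree $g/2$. In the second case, any totally real quadratic extension of $E$ that is nonsplit at the ramified primes of $\mathcal D$ embeds in $\mathcal D$. So in both cases $\mathcal D$ contains a totally real field $K$ of degree $g$. An isogenous variety has an action of $\cO_K$, and Theorem~\ref{uniform} applies.

(2) If $A$ is of type IV, then $E$ is a CM field. Some embedding of $E$ has a different multiplicity in $\Lie A$ from its conjugate. This is clear if $e=2g$, and follows from Shimura's result otherwise. We may assume that $\cO_E$ acts on $A$.

Let $p$ be a large prime whose Frobenius in the Galois closure of $E$ is complex conjugation. Such primes have positive density. At an ordinary prime above $p$, the Verschiebung would give an $\cO_E$-linear isomorphism $(\Lie\bar A)^{(p)}\to\Lie\bar A$. Conjugate embeddings would then have equal multiplicities, a contradiction.
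\end{proof}

\subsection{Application to modular forms}

\begin{proof}[Proof of Theorem~\ref{forms}]
In the Hilbert case, $K_f$ is totally real of degree $\dim A_f$, and $A_f$ is not of CM type. So Theorem~\ref{uniform} applies to an isogenous variety.

In the classical case, $\End_{\Qb}(A_f)\otimes\Q$ is central simple over a totally real field and contains $K_f$ as a maximal commutative subalgebra \cite[\S5]{Ri}. Hence $A_f$ is isogenous over $\Qb$ to a power of a variety as in Theorem~\ref{main}\,(1), of dimension at most $g$.

In both cases $\cE_{A_f}(x)\ll x^{1-\delta(g)}$. At a good prime $\fp\mid p$, the characteristic polynomial of Frobenius on $A_f$ is congruent modulo $p$ to $X^g\,\mathrm N_{K_f/\Q}(X-a_\fp(f))$. As observed in \cite[\S3]{WZ}, it follows that $A_f$ is ordinary at $\fp$ exactly when $a_\fp(f)$ is prime to $p$.
\end{proof}

\begin{thebibliography}{WYZ}

\bibitem[Au]{Au} P.~Autissier, \emph{Un lemme matriciel effectif pour les vari\'et\'es ab\'eliennes principalement polaris\'ees}, Bull. Soc. Math. France \textbf{141} (2013).

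\bibitem[BP]{BP} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem[CL]{CL} T.~Can and Y.~Lin, \emph{Density of $\mu$-ordinary primes for K3 surfaces}, arXiv:2609.34093.

\bibitem[Ch]{Ch} F.~Charles, \emph{Birational boundedness for holomorphic symplectic varieties, Zarhin's trick for K3 surfaces, and the Tate conjecture}, Ann. of Math. \textbf{184} (2016), 487--526.

\bibitem[El]{El} N.~Elkies, \emph{Distribution of supersingular primes}, Ast\'erisque \textbf{198--200} (1991), 127--132.

\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fi]{Fi} F.~Fit\'e, \emph{Ordinary primes for some varieties with extra endomorphisms}, Publ. Mat. \textbf{68} (2024); arXiv:2005.10185.

\bibitem[Ga]{Ga} P.~X.~Gallagher, \emph{A larger sieve}, Acta Arith. \textbf{18} (1971), 77--81.

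\bibitem[HB]{HB} D.~R.~Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002), 553--595.

\bibitem[Ka]{Ka} M.~Kaneko, \emph{Supersingular $j$-invariants as singular moduli mod $p$}, Osaka J. Math. \textbf{26} (1989), 849--855.

\bibitem[KR]{KR} S.~Kudla and M.~Rapoport, \emph{Arithmetic Hirzebruch--Zagier cycles}, J. Reine Angew. Math. \textbf{515} (1999), 155--244.

\bibitem[KS]{KS} M.~Kuga and I.~Satake, \emph{Abelian varieties attached to polarized $K_3$-surfaces}, Math. Ann. \textbf{169} (1967), 239--242.

\bibitem[Mu]{Mu} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977), 239--272.

\bibitem[Og]{Og} A.~Ogus, \emph{Hodge cycles and crystalline cohomology}, in: Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. \textbf{900}, Springer, 1982.

\bibitem[OM]{OM} O.~T.~O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

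\bibitem[Pi]{Pi} R.~Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. Reine Angew. Math. \textbf{495} (1998), 187--237.

\bibitem[Ri]{Ri} K.~Ribet, \emph{Twists of modular forms and endomorphisms of abelian varieties}, Math. Ann. \textbf{253} (1980), 43--62.

\bibitem[Sa]{Sa} W.~Sawin, \emph{Ordinary primes for Abelian surfaces}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016), 566--568.

\bibitem[Sh]{Sh} G.~Shimura, \emph{On analytic families of polarized abelian varieties and automorphic functions}, Ann. of Math. \textbf{78} (1963), 149--192.

\bibitem[Si]{Si} A.~Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra \textbf{77} (1992), 253--262.

\bibitem[Su]{Su} J.~Suh, \emph{Ordinary primes in Hilbert modular varieties}, Compos. Math. \textbf{156} (2020), 647--678.

\bibitem[WYZ]{WYZ} H.~Wang, S.~Yi and B.~Zhang, \emph{A positive proportion of primes are ordinary for Ramanujan's discriminant}, arXiv:2612.16169.

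\bibitem[WZ]{WZ} T.~Wang and P.~Zhang, \emph{Ordinary primes for $\GL_2$-type abelian varieties and weight $2$ modular forms}, arXiv:2503.21111.

\bibitem[Zh]{Zh} S.~Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math. \textbf{153} (2001), 27--147.

\end{thebibliography}

\end{document}
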